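\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tb}{tb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\title[QC distortion of the vertical axis]{Quasiconformal distortion of the vertical axis in Heisenberg groups and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vertical axis of the Heisenberg group $\Heis^n$ has dimension two. Heinonen and Semmes asked whether a quasiconformal self-map can make it rectifiable. For every $n\ge2$ we construct a quasiconformal map which carries the axis onto a horizontal line. For $n=1$ we show that the dimension of the axis can be brought arbitrarily close to one, but that no limit of smooth contact maps which is quasiconformal makes it rectifiable. As an application, we obtain quasi-isometries of complex hyperbolic spaces which take a complex line to a real plane.
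\end{abstract}

\maketitle

\section{Introduction}

Quasiconformal mappings need not preserve dimension, and the extent to which they can change it has been studied since the work of Gehring and V\"ais\"al\"a \cite{GV}. The basic Euclidean estimates bound the dimension of $f(E)$ in terms of the dimension of $E$ and the dilatation of $f$. Astala \cite{Astala} found the sharp planar bounds for Hausdorff dimension. Chrontsios Garitsis and Tyson proved bounds of the same form for the Assouad dimension and spectrum \cite{CGT1}, and recently for the lower dimension and spectrum \cite{CGT2}. They used these bounds to estimate the dilatation needed to carry one given set onto another. The subject is surveyed in \cite{Tyson}.

Such estimates lose their force when the dilatation is unrestricted, and two questions about a given set $E$ remain. The first is to find its \emph{global quasiconformal dimension} \cite{MT}, the infimum of $\dim_H f(E)$ over all quasiconformal self-maps $f$ of the ambient space. The second is to decide whether $E$ can be mapped onto a standard model. Positive answers require the construction of mappings. This is especially difficult in the Heisenberg groups $\Heis^n=\C^n\times\R$, where a quasiconformal map must satisfy the contact equations and there is no counterpart of the measurable Riemann mapping theorem. Kor\'anyi and Reimann \cite{KR1,KR2} produced examples by means of flows, and Balogh \cite{Balogh} used these to distort the dimension of Cantor sets.

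The simplest connected test case is the \emph{vertical axis}
$$
V=\{(0,t):t\in\R\}.
$$
The Carnot--Carath\'eodory distance on $V$ is a constant multiple of $|t-t'|^{1/2}$. Thus the Hausdorff, Assouad and lower dimensions of $V$ all equal two, although $V$ is quasisymmetrically equivalent to the \emph{horizontal line}
$$
L=\{(xe_1,0):x\in\R\},
$$
which is isometric to $\R$. Heinonen and Semmes \cite[Question 25]{HS} asked whether a quasiconformal self-map of the Heisenberg group can take $V$ to a locally rectifiable curve. Our main result shows that it can in every Heisenberg group other than the first. We write $\delta_r(\zeta,t)=(r\zeta,r^2t)$ for the dilations.

\begin{theorem}\label{thm:main}
Let $n\ge2$. There is a quasiconformal homeomorphism $f:\Heis^n\to\Heis^n$ such that
$$
f(0,t)=(te_1,0)\qquad\text{for all }t\in\R.
$$
The map $f$ is a $C^\infty$ diffeomorphism of $\Heis^n\setminus V$ onto $\Heis^n\setminus L$, and $f\circ\delta_m=\delta_{m^2}\circ f$ for some $m>1$.
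\end{theorem}

In the first Heisenberg group the construction comes arbitrarily close to dimension one.

\begin{theorem}\label{thm:H1}
For each $s>1$ there is a quasiconformal homeomorphism $f:\Heis^1\to\Heis^1$, which is a $C^\infty$ contact diffeomorphism off $V$, such that $\dim_A f(I)\le s$ for every bounded segment $I\subset V$. In particular, $\dim_H f(V)\le s$.
\end{theorem}

Hence the global quasiconformal dimension of $V$ equals one for every $n\ge1$. To our knowledge, no quasiconformal map lowering the dimension of $V$ by any amount was known before.

The difference between the two theorems has a topological cause. Let $\mathcal S_0$ be the set of homeomorphisms of $\Heis^1$ which, off $V$, are $C^\infty$ diffeomorphisms preserving the horizontal distribution. Let $\mathcal S$ be the set of homeomorphisms of $\Heis^1$ which are locally uniform limits of elements of $\mathcal S_0$. No bound on the dilatation of the approximating maps is required.

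\begin{theorem}\label{thm:obstruction}
If $f\in\mathcal S$ is quasiconformal, then $f(V)$ contains no nondegenerate rectifiable arc.
\end{theorem}

The question of Heinonen and Semmes is usually stated for $n=1$, and in that case our answer is incomplete: we do not know whether every quasiconformal self-map of $\Heis^1$ belongs to $\mathcal S$.

Theorem \ref{thm:main} has a consequence for the large-scale geometry of complex hyperbolic space $\C H^{k}$. This space has two kinds of totally geodesic surfaces, the complex lines and the totally real planes.

\begin{corollary}\label{cor:QI}
For each $k\ge3$ there is a quasi-isometry of $\C H^k$ under which the image of a complex line lies at finite Hausdorff distance from a totally real geodesic plane.
\end{corollary}

The closest earlier results come from $C^0$ contact topology. Stoki\'c \cite{Stokic} constructed, in dimensions five and higher, a uniform limit of contact diffeomorphisms which takes a horizontal curve to a transverse one. Dimitroglou Rizell and Sullivan \cite{DRS} showed that this cannot happen in dimension three. Stoki\'c's theorem involves no control of dilatation, and such control is the content of Theorem \ref{thm:main}. Theorem \ref{thm:obstruction} combines a blow-up with the idea of \cite{DRS}, which is to play a thin tube about a transverse knot against Bennequin's inequality. We also mention that Antonelli and Young \cite{AY} constructed curves in $\Heis^1$ which satisfy a vertical cone condition and have dimension less than two.

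Our maps are assembled from shells, one at each scale, as in the classical Euclidean constructions \cite{GV,TV}. The new point is the way in which the shells are found. A thin tube about a horizontal curve contains a contact copy of a tube about $V$, and a tube about $V$ contains a horizontal helix. Alternating these two inclusions gives a nested sequence of tubes. We prove that the region between consecutive tubes is a contact copy of a standard shell about $V$, with matching boundary values. If $n\ge2$ the helix can be straightened, and all the tubes may be taken to be dilates of the first. If $n=1$ the helices remain, and the distortion which they introduce has to be cancelled at every step.

Section \ref{sec:background} fixes notation, lists the facts from contact geometry that we use, and describes three explicit examples. Theorems \ref{thm:main} and \ref{thm:H1} are proved in Section \ref{sec:proofs}, and their applications are given in Section \ref{sec:applications}. Section \ref{sec:obstruction} contains the proof of Theorem \ref{thm:obstruction}.

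\section{Background}\label{sec:background}

The Heisenberg group $\Heis^n$ is $\C^n\times\R$ with the product
$$
(\zeta,t)\cdot(\zeta',t')=\Bigl(\zeta+\zeta',\,t+t'+\tfrac12\operatorname{Im}\sum_j\zeta_j\overline{\zeta_j'}\Bigr).
$$
It carries the left-invariant contact form
$$
\theta=dt+\alpha(\zeta),\qquad \alpha(\zeta)=\tfrac12\operatorname{Im}\sum_j\overline{\zeta_j}\,d\zeta_j .
$$
Note that $\alpha(g\zeta)=g^2\alpha(\zeta)$ for every real function $g$. Vectors in $\ker\theta$ are \emph{horizontal}, and we identify them with their projections to $\C^n$. The Carnot--Carath\'eodory distance $d(p,q)$ is the infimal length of horizontal curves from $p$ to $q$. We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. For instance,
\begin{equation}\label{eq:ballbox}
d\bigl((0,u),(\zeta,t)\bigr)\asymp|\zeta|+|t-u|^{1/2}.
\end{equation}

We use a second system of coordinates, written in square brackets. Put $\zeta=(x+iy,w)$ with $w\in\C^{n-1}$, put $z=t+\tfrac12xy$, and denote the point $(\zeta,t)$ by $[x,y,w,z]$. The entry $w$ is absent when $n=1$. Then
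$$
\theta=dz-y\,dx+\alpha(w),\qquad \delta_r[x,y,w,z]=[rx,ry,rw,r^2z].
$$
The left translations along $V$ and along $L$ are the isometries
$$
\tau_c(\zeta,t)=(\zeta,t+c),\qquad \ell_c[x,y,w,z]=[x+c,y,w,z].
$$
A map is \emph{$\tau$-periodic} if it commutes with $\tau_1$, and \emph{$\ell$-periodic} if it commutes with $\ell_1$. The closed tubes
$$
W_R=\{|\zeta|\le R\},\qquad N_R=\{|y|\le R,\ |w|\le R,\ |z|\le R^2\}
$$
about $V$ and $L$ are compact modulo $\tau_1$ and $\ell_1$, respectively.

Any two points $p,q\in N_R$ can be joined inside $N_R$ by a horizontal curve of length at most
\begin{equation}\label{eq:paths}
|x(p)-x(q)|+12R.
\end{equation}
Indeed, from either point one reaches $L$ by moving $w$ radially to $0$, moving $y$ to $R$, following $\pm(\partial_x+y\partial_z)$ until $z=0$, and moving $y$ to $0$.

The Hausdorff, Assouad and lower dimensions, denoted $\dim_H$, $\dim_A$ and $\dim_L$, are taken with respect to $d$; see \cite{Fraser}. Thus $\dim_AE$ is the infimum of those $s$ for which the intersection of $E$ with any ball of radius $\rho$ can be covered by $\lesssim(\rho/r)^s$ sets of diameter at most $r$, whenever $0<r<\rho$.

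\subsection{Quasiconformal mappings}

A homeomorphism $f$ between domains in $\Heis^n$ is \emph{quasiconformal} if its linear dilatation
$$
H_f(p)=\limsup_{r\to0}\frac{\max\{d(f(p),f(q)):d(p,q)=r\}}{\min\{d(f(p),f(q)):d(p,q)=r\}}
$$
is bounded independently of $p$. Quasiconformal self-maps of $\Heis^n$ are quasisymmetric \cite{KR2,HK}.

By a \emph{contact map} we mean a $C^\infty$ local diffeomorphism $h$ such that $h^*\theta$ is a positive multiple of $\theta$. Its \emph{horizontal differential} $D_Hh(p)$ is the restriction of $Dh(p)$ to horizontal vectors. It belongs to the group $\mathcal G$ of positive multiples of symplectic matrices. Since $d$ is a length metric,
\begin{equation}\label{eq:dilatation}
H_h(p)\le\|D_Hh(p)\|\,\|D_Hh(p)^{-1}\|.
\end{equation}

\subsection{Contact isotopies}

Every smooth function $H$ determines a unique vector field $Z_H$ which satisfies $\theta(Z_H)=H$ and whose flow consists of contact maps \cite[Section 2.3]{Geiges}. The function $H$ is called the \emph{Hamiltonian} of the flow. When $n=1$,
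\begin{equation}\label{eq:field}
Z_H=-H_y\,\partial_x+(H_x+yH_z)\,\partial_y+(H-yH_y)\,\partial_z .
\end{equation}
We need the following standard facts.

\begin{proposition}\label{prop:contact}
Let $Y$ be one of the contact manifolds $\Heis^n/\langle\tau_1\rangle$ and $\Heis^n/\langle\ell_1\rangle$.
\begin{itemize}
\item[(a)] Let $h_s$, $0\le s\le1$, be a smooth family of contact embeddings into $Y$ of a neighborhood of a compact set $A\subset Y$. Let $U$ be an open set containing every $h_s(A)$. Then there is a contact isotopy $G_s$, compactly supported in $U$, with $G_0=\id$ and $G_s\circ h_0=h_s$ on $A$.
\item[(b)] If $\Lambda_s:\R/\Z\to Y$, $0\le s\le1$, is a smooth family of horizontal embeddings, then there is a compactly supported contact isotopy $G_s$ with $G_0=\id$ and $G_s\circ\Lambda_0=\Lambda_s$.
\item[(c)] If $n=1$ and $\Lambda_0,\Lambda_1:\R/\Z\to Y$ are smooth horizontal embeddings, then $\Lambda_1\circ\Lambda_0^{-1}$ extends to a diffeomorphism between neighborhoods of the two curves which preserves $\ker\theta$.
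\end{itemize}
\end{proposition}

For (a), multiply the Hamiltonian $\theta(\partial_sh_s)\circ h_s^{-1}$ by a cutoff function equal to one near $h_s(A)$. Parts (b) and (c) follow from \cite[Theorems 2.6.2 and 2.5.8]{Geiges}. We always lift the resulting isotopies to periodic isotopies of $\Heis^n$ which start at the identity.

\subsection{Examples}

\begin{example}[A half-space]\label{ex:psi}
The formula
$$
\psi[x,y,w,z]=[\,z-y,\ -e^{-x},\ e^{-x/2}w,\ e^{-x}y\,]
$$
defines a diffeomorphism of $\Heis^n$ onto the half-space $\{y<0\}$, whose boundary contains $L$. It is a contact map, because
$$
\psi^*\theta=d(e^{-x}y)+e^{-x}d(z-y)+e^{-x}\alpha(w)=e^{-x}\theta .
$$
It turns vertical translations into horizontal ones: $\psi\circ\tau_c=\ell_c\circ\psi$. Let $S_r[x,y,w,z]=[rx,y/r,w,z]$, which is a $\tau$-periodic contact map. If $M=m^2$, then
\begin{equation}\label{eq:psi-scaling}
\delta_{1/M}\circ\psi=\psi\circ\ell_{\log M}\circ S_m\circ\delta_{1/m},
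\end{equation}
as one sees by applying $\psi$ to $[x+\log M,\,y/M,\,w/m,\,z/M]$.
\end{example}

\begin{example}[Twists]\label{ex:twist}
For $\beta\in\R$ and $\beta|\zeta_1|^2<2$ put
$$
\Theta_\beta(\zeta,t)=\bigl(\mu^{1/2}(e^{i\beta t}\zeta_1,w),\,t\bigr),\qquad \mu=\bigl(1-\tfrac12\beta|\zeta_1|^2\bigr)^{-1}.
$$
Then $\Theta_\beta^*\theta=dt+\mu\bigl(\alpha(\zeta)+\tfrac12\beta|\zeta_1|^2dt\bigr)=\mu\theta$. Wherever the maps are defined,
\begin{equation}\label{eq:twist}
\Theta_\beta\circ\Theta_{\beta'}=\Theta_{\beta+\beta'},\qquad \delta_{1/m}\circ\Theta_\beta=\Theta_{m^2\beta}\circ\delta_{1/m}.
\end{equation}
The map $\Theta_\beta$ is $\tau$-periodic if $\beta\in2\pi\Z$. For every $\beta$ it conjugates $\tau_c$ to the composition of $\tau_c$ with a rotation. Hence $D_H\Theta_\beta$ and its inverse are bounded on any tube $W_R$ contained in the domain.
\end{example}

\begin{example}[A helix]\label{ex:helix}
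The curve $\gamma(s)=(\pi^{-1/2}e^{-2\pi is}e_1,\,s)$ is horizontal and embedded, and $\gamma(s+1)=\tau_1\gamma(s)$. Therefore $\Lambda=\psi\circ\gamma$ is a horizontal embedded curve in $\{y<0\}$ with $\Lambda(s+1)=\ell_1\Lambda(s)$.
\end{example}

The next lemma is the source of the difference between $n=1$ and $n\ge2$.

\begin{lemma}\label{lem:sigma}
There are $\eps>0$ and an $\ell$-periodic contact embedding $\sigma$ of a neighborhood of $N_\eps$ into $\{y<0\}$ such that $\sigma[s,0,0,0]=\Lambda(s)$ for all $s$. If $n\ge2$, then $\sigma$ can be chosen to extend to an $\ell$-periodic contact diffeomorphism of $\Heis^n$ which is the identity outside some tube $N_R$.
\end{lemma}

\begin{proof}
If $n=1$, apply Proposition \ref{prop:contact}(c) in $\Heis^1/\langle\ell_1\rangle$ and lift. If the resulting map reverses the sign of $\theta$, precompose it with $[x,y,z]\mapsto[x,-y,-z]$.

Let $n\ge2$ and write $\Lambda(s)=[x(s),y(s),0,z(s)]$. For $0\le u\le1$ define $\Lambda_u=[x_u,y_u,w_u,z_u]$ by
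\begin{gather*}
x_u(s)=(1-u)s+ux(s),\qquad y_u(s)=uy(s)+b_u,\\
w_u(s)=u(1-u)(e^{2\pi is},0,\dots,0),\\
z_u(s)=uz(0)+\int_0^s\bigl(y_ux_u'-\pi u^2(1-u)^2\bigr).
\end{gather*}
These curves are horizontal. Since $\int_0^1x_u'=1$, there is a unique constant $b_u$ for which $z_u$ has period one. It depends smoothly on $u$, and $b_0=b_1=0$. Thus $\Lambda_0(s)=[s,0,0,0]$ and $\Lambda_1=\Lambda$. Each $\Lambda_u$ defines an embedding $\R/\Z\to\Heis^n/\langle\ell_1\rangle$; for $0<u<1$ the component $w_u$ is already an embedding. Proposition \ref{prop:contact}(b) now provides $\sigma$.

In both cases $\sigma(N_\eps)\subset\{y<0\}$ for small $\eps$, by periodicity.
\end{proof}

We fix $\sigma$ and $\eps$ for the rest of the paper.

\section{Quasiconformal distortion of the vertical axis}\label{sec:proofs}

Sections \ref{subsec:tubes}--\ref{subsec:iteration} apply to every $n\ge1$. They reduce Theorems \ref{thm:main} and \ref{thm:H1} to the choice of a sequence of correcting maps, which is made in Sections \ref{subsec:main} and \ref{subsec:H1}.

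\subsection{On tubes about transverse curves}\label{subsec:tubes}

The following lemma is a version of the uniqueness of tubular neighborhoods. We prove it by the method of Gray and Moser.

\begin{lemma}\label{lem:germ}
Let $h$ be a $\tau$-periodic contact embedding of a tube about $V$. Suppose that the $t$-coordinate of the curve $u\mapsto h(0,u)$ has positive derivative. Then there are $k\in\Z$, $\eta>0$ and a $\tau$-periodic contact diffeomorphism $G_0$ of $\Heis^n$, equal to the identity outside some tube $W_R$, such that
$$
h=G_0\circ\Theta_{2\pi k}\qquad\text{on }W_\eta .
$$
\end{lemma}

\begin{proof}
Call a smooth $\tau$-periodic map of a tube about $V$ \emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(i)] Its restriction to $V$ is a curve $g$ with $dt(g')>0$ and $\theta(g')>0$.
\item[(ii)] At each point $(0,u)$ its differential takes horizontal vectors to horizontal vectors, by a matrix $A(u)\in\mathcal G$.
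\end{itemize}
An admissible map embeds every sufficiently thin tube, uniformly in compact families. The maps $h$ and $\Theta_{2\pi k}$, $k\in\Z$, are admissible.

We first join $h$ to some $\Theta_{2\pi k}$ through admissible maps. Every pair $(g,A)$ satisfying (i), (ii) and the periodicity condition is realized by the map
$$
(\zeta,u)\mapsto g(u)\cdot(A(u)\zeta,0).
$$
Two admissible maps with the same pair have the same $1$-jet along $V$, so the straight-line homotopy between them is admissible. It therefore suffices to deform $g$ and $A$. Write $g=(\xi,v)$ with $\xi\in\C^n$ and $v\in\R$. The curves $g_r=(r\xi,v)$, $0\le r\le1$, satisfy (i), since
$$
\theta(g_r')=(1-r^2)v'+r^2\theta(g')>0 .
$$
Next deform $v(u)$ linearly to $u$. Finally, $\mathcal G$ deformation retracts onto $U(n)$, so the loop $A$ is homotopic to $\diag(e^{2\pi iku},1,\dots,1)$ for some $k\in\Z$. We have reached the pair of $\Theta_{2\pi k}$. Let $h_s$ be a smooth path of admissible maps with $h_0=\Theta_{2\pi k}$ and $h_1=h$.

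We now make this a path of contact maps. For $s,r\in[0,1]$ put
$$
\theta_{s,r}=(1-r)\theta+r\,h_s^*\theta .
$$
At points of $V$, the form $\theta_{s,r}$ is a positive multiple of $\theta$, and $d\theta_{s,r}$ restricts on $\ker\theta$ to a positive multiple of $d\theta$. Hence all the $\theta_{s,r}$ are contact forms on one thin tube. There we define a vector field $Z_{s,r}\in\ker\theta_{s,r}$ by requiring that
$$
d\theta_{s,r}(Z_{s,r},\cdot)+\partial_r\theta_{s,r}=0\qquad\text{on }\ker\theta_{s,r}.
$$
This field vanishes on $V$. It vanishes identically when $s=0$ or $s=1$, because $h_0$ and $h_1$ are contact maps. Let $\Phi_{s,r}$ be its flow in the variable $r$, which is defined on a thinner tube for all $s,r\in[0,1]$. By Cartan's formula, $\partial_r(\Phi_{s,r}^*\theta_{s,r})$ is a multiple of $\Phi_{s,r}^*\theta_{s,r}$. So $\Phi_{s,1}^*h_s^*\theta$ is a positive multiple of $\theta$. Thus $h_s\circ\Phi_{s,1}$ is a path of $\tau$-periodic contact embeddings from $\Theta_{2\pi k}$ to $h$, and Proposition \ref{prop:contact}(a) gives $G_0$.
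\end{proof}

\subsection{Construction of one shell}\label{subsec:shell}

For $m>1$ we put
$$
M=m^2,\qquad \kappa=\sigma\circ\delta_{1/M}.
$$
The map $\kappa$ takes a tube about $L$ to a thin tube about the helix $\Lambda$. The next proposition relates it to the dilation $\delta_{1/m}$ of a tube about $V$. It is important that $R$ and $\Omega$ do not depend on $m$.

\begin{proposition}\label{prop:shell}
There is $R>2$ with $\sigma(N_\eps)\subset\psi(W_{R-1})$ such that the following holds, with $\Omega=\psi(W_R)$, for all sufficiently large $m$. There are a closed smoothly bounded set $T$, with $W_{R-1}\subset T\subset W_{R+1}$, and contact diffeomorphisms $\chi_0,\chi_1:T\to\Omega$ such that
\begin{itemize}
\item[(i)] $\chi_1\circ\chi_0^{-1}$ is the identity outside $\psi(W_{R-1})$;
\item[(ii)] $\chi_1\circ\delta_{1/m}=\kappa\circ\chi_0$ on $T$;
\item[(iii)] $\|D_H\chi_i\|$, $\|(D_H\chi_i)^{-1}\|$ and $|x\circ\chi_i-t|$ are bounded on $T$ for $i=0,1$.
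\end{itemize}
\end{proposition}

\begin{proof}
The map $\Sigma=\psi^{-1}\circ\sigma\circ\psi$ is a $\tau$-periodic contact embedding of $\psi^{-1}(\interior N_\eps)$. For large $c$ its domain contains
$$
Q=\{[x,y,w,z]:x\ge c-1,\ |y|\le1,\ |w|\le1\}.
$$
We have $\psi(\ell_c(0,u))=[u,-e^{-c},0,0]$. Hence the curves $u\mapsto\Sigma(\ell_c(0,u))$ converge in $C^1$ to $\psi^{-1}\circ\Lambda=\gamma$ as $c\to\infty$. The $t$-coordinate of $\gamma(u)$ is $u$. So we can fix a large $c$ for which Lemma \ref{lem:germ} applies to $\Sigma\circ\ell_c$. We obtain $k$, $G_0$ and $0<\eta<1$ with
\begin{equation}\label{eq:G0}
\Sigma\circ\ell_c=G_0\circ\Theta_{2\pi k}\qquad\text{on }W_\eta .
\end{equation}
Fix $R>2$ so that the interior of $W_{R-1}$ contains both the support of $G_0$ and $\psi^{-1}(\sigma(N_\eps))$. The latter set contains the image of $\Sigma$.

Now let $m$ be so large that $R/m<\eta$ and $\log M\ge c+R$. Consider the path of $\tau$-periodic contact maps formed by
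$$
\ell_s\quad(c\le s\le\log M),\qquad\text{followed by}\qquad \ell_{\log M}\circ S_r\quad(1\le r\le m).
$$
Each of these maps takes $W_{R/m}$ into $Q$. Compose them with $\Sigma$ and apply Proposition \ref{prop:contact}(a). This gives a $\tau$-periodic contact diffeomorphism $G_1$, supported in $W_{R-1}$, such that
\begin{equation}\label{eq:G1}
G_1\circ\Sigma\circ\ell_c=\Sigma\circ\ell_{\log M}\circ S_m\qquad\text{on }W_{R/m}.
\end{equation}
Put $G=G_1\circ G_0$. By \eqref{eq:G0}, \eqref{eq:G1} and \eqref{eq:psi-scaling},
\begin{equation}\label{eq:G}
\psi\circ G\circ\Theta_{2\pi k}\circ\delta_{1/m}=\kappa\circ\psi\qquad\text{on }W_R .
\end{equation}

It remains to remove the twist. Let $\beta=-2\pi k/(M-1)$. Then $2\pi k+M\beta=\beta$, so \eqref{eq:twist} gives
\begin{equation}\label{eq:untwist}
\Theta_{2\pi k}\circ\delta_{1/m}\circ\Theta_\beta=\Theta_\beta\circ\delta_{1/m}.
\end{equation}
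Since $\beta\to0$ as $m\to\infty$, for large $m$ the set $T=\Theta_{-\beta}(W_R)$ is defined and lies between $W_{R-1}$ and $W_{R+1}$. Put
$$
\chi_0=\psi\circ\Theta_\beta,\qquad \chi_1=\psi\circ G\circ\Theta_\beta .
$$
Property (i) holds because $G$ is supported in $W_{R-1}$, and (ii) follows from \eqref{eq:G} and \eqref{eq:untwist}. For (iii), note that $\psi$ and $\psi\circ G$ intertwine $\tau_1$ with $\ell_1$, that $\Theta_\beta$ preserves $t$, and use Example \ref{ex:twist}.
\end{proof}

\subsection{Iteration}\label{subsec:iteration}

Let $N=N_{R'}$ be any tube which contains $\Omega$ in its interior. Let $m\ge2$ be so large that Proposition \ref{prop:shell} applies and
\begin{equation}\label{eq:m-large}
\delta_{1/m}(T)\subset\interior T,\qquad \delta_{1/M}(N)\subset N_{\eps/2}.
\end{equation}
Then $\kappa$ is defined on a neighborhood of $N$, and
$$
\kappa(N)\subset\psi(W_{R-1})\subset\Omega\subset N .
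$$
Given contact diffeomorphisms $P_0,P_1,\dots$ of $\Heis^n$ which are the identity outside $N$, define embeddings $\phi_j:N\to N$ by
\begin{equation}\label{eq:phi}
\phi_0=P_0,\qquad \phi_{j+1}=\phi_j\circ\kappa\circ P_{j+1}.
\end{equation}
For $u\in\R$ put
$$
p_j(u)=[M^ju,0,0,0],\qquad r_j(u)=\|D_H\phi_j(p_j(u))\|.
$$

\begin{proposition}\label{prop:iteration}
Assume that there is a constant $C$ such that, for all $j$,
\begin{itemize}
\item[(H1)] $\|D_HP_j\|$, $\|(D_HP_j)^{-1}\|$ and $|x\circ P_j-x|$ are bounded by $C$;
\item[(H2)] $\|D_H\phi_j(p)\|\,\|D_H\phi_j(q)^{-1}\|\le C$ for all $p,q\in N$ with $|x(p)-x(q)|\le1$.
\end{itemize}
Assume also that
\begin{itemize}
\item[(H3)] $\sup_N\|D_H\phi_j\|\to0$ as $j\to\infty$.
\end{itemize}
Then there is a continuous injection $F:T\to P_0(\Omega)$ with the following properties. It is quasiconformal in $\interior T$, it is a contact map off $V$, it equals $P_0\circ\chi_0$ near $\partial T$, and $|x\circ F-t|$ is bounded. Moreover,
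\begin{equation}\label{eq:limit}
F(0,u)=\lim_{j\to\infty}\phi_j(p_j(u)),
\end{equation}
and there is $C'>1$ such that for $p=(0,u)$, $q\in T$ and $j\ge0$,
\begin{align}
d(F(p),F(q))&\le C'r_j(u)&&\text{if }d(p,q)\le m^{-j}/C',\label{eq:upper}\\
d(F(p),F(q))&\ge r_j(u)/C'&&\text{if }d(p,q)\ge C'm^{-j},\label{eq:lower}
\end{align}
and
\begin{equation}\label{eq:consecutive}
r_j(u)/C'\le r_{j+1}(u)\le C'r_j(u).
\end{equation}
\end{proposition}

\begin{proof}
Implicit constants in this proof may depend on $m$, but not on $j$ or on the points involved. By chaining, (H2) holds whenever $|x(p)-x(q)|\lesssim1$, with a larger constant.

\medskip
\noindent\textbf{Step 1: the map off $V$.}
Let $\widehat P_j$ be $\kappa\circ P_j\circ\kappa^{-1}$ on $\kappa(N)$ and the identity elsewhere. It is a contact diffeomorphism supported in $\psi(W_{R-1})$, and it satisfies (H1) with a larger constant. Put $T_j=\delta_{m^{-j}}(T)$ and $\Omega_j=\phi_j(\Omega)$. The map
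\begin{equation}\label{eq:Fj}
F_j=\phi_j\circ\widehat P_{j+1}\circ\chi_1\circ\delta_{m^j}
\end{equation}
is a contact diffeomorphism of $T_j$ onto $\Omega_j$. By Proposition \ref{prop:shell}(i),
$$
F_j=\phi_j\circ\chi_0\circ\delta_{m^j}\qquad\text{near }\partial T_j .
$$
By Proposition \ref{prop:shell}(ii),
$$
F_j=\phi_j\circ\widehat P_{j+1}\circ\kappa\circ\chi_0\circ\delta_{m^{j+1}}=\phi_{j+1}\circ\chi_0\circ\delta_{m^{j+1}}\qquad\text{on }T_{j+1}.
$$
Thus $F_j$ maps $T_{j+1}$ onto $\Omega_{j+1}$, and it agrees with $F_{j+1}$ near $\partial T_{j+1}$. Define $F=F_j$ on $T_j\setminus T_{j+1}$. This is an injective contact map of $T\setminus V$ which takes $T_j\setminus T_{j+1}$ onto $\Omega_j\setminus\Omega_{j+1}$. By (H1), (H2) and Proposition \ref{prop:shell}(iii), the right side of \eqref{eq:dilatation} is uniformly bounded for each factor in \eqref{eq:Fj}. So $H_F$ is bounded off $V$.

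\medskip
\noindent\textbf{Step 2: extension to $V$.}
For $q\in T_j\setminus V$ let $E_j(q)=\phi_j^{-1}(F(q))\in\Omega$. We claim that
\begin{equation}\label{eq:location}
|x(E_j(q))-M^jt(q)|\lesssim1 .
\end{equation}
If $q\notin T_{j+1}$, this follows from \eqref{eq:Fj} and Proposition \ref{prop:shell}(iii). If $q\in T_{j+1}$, then $E_j(q)=\kappa(P_{j+1}(E_{j+1}(q)))$. By (H1) and the periodicity of $\sigma$,
\begin{equation}\label{eq:one-step}
|x(\kappa(P_{j+1}(p)))-x(p)/M|\lesssim1\qquad\text{for }p\in N .
\end{equation}
So the left side of \eqref{eq:location} is at most a constant plus $1/M$ times the corresponding quantity for $j+1$. The claim follows by summing a geometric series.

Suppose that $q\in T_j\setminus V$ and $|t(q)-u|\le M^{-j}$. By \eqref{eq:location} and \eqref{eq:paths}, the points $E_j(q)$ and $p_j(u)$ are joined in $N$ by a horizontal curve of bounded length. Hence (H2) gives
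\begin{equation}\label{eq:osc}
d\bigl(F(q),\phi_j(p_j(u))\bigr)\lesssim r_j(u).
\end{equation}
By (H3), $F$ extends continuously to $V$ and \eqref{eq:limit} holds. Estimate \eqref{eq:upper} follows from \eqref{eq:osc} and \eqref{eq:ballbox}. Estimate \eqref{eq:consecutive} follows from \eqref{eq:phi}, \eqref{eq:one-step}, (H1) and (H2).

As $q$ tends to a point $p\in V$, the points $E_j(q)$ stay in a compact subset of $\kappa(N)$, by \eqref{eq:location}. Therefore $F(p)\in\phi_j(\kappa(N))$. So $E_j(p)$ is defined, lies in $\kappa(N)$, and satisfies \eqref{eq:location}. The case $j=0$ of \eqref{eq:location} shows that $|x\circ F-t|$ is bounded.

\medskip
\noindent\textbf{Step 3: the lower bound.}
By periodicity there is $a>0$ such that every closed ball of radius $a$ centered in $\kappa(N)$ lies in $\interior\Omega$. Let $p=(0,u)$, and let $B$ be the open ball of radius $a$ about $E_j(p)$. A horizontal curve from $F(p)$ to the complement of $\phi_j(B)$ has an initial arc whose preimage under $\phi_j$ has length at least $a$. By (H2), that arc has length $\gtrsim r_j(u)$. Hence
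$$
d(F(p),F(q))\gtrsim r_j(u)\qquad\text{unless }F(q)\in\phi_j(B).
$$
If $F(q)\in\phi_j(B)\subset\Omega_j$, then $q\in T_j$ by Step 1, and $|t(q)-u|\lesssim M^{-j}$ by \eqref{eq:location}. So $d(p,q)\lesssim m^{-j}$. This proves \eqref{eq:lower}, and in particular $F$ is injective.

Finally, given a small $r>0$, let $j$ be the largest integer with $r\le m^{-j}/C'$, and let $j'$ be the smallest integer with $r\ge C'm^{-j'}$. Then $j'-j$ is bounded. By \eqref{eq:upper}, \eqref{eq:lower} and \eqref{eq:consecutive}, we have $d(F(p),F(q))\asymp r_j(u)$ whenever $d(p,q)=r$. So $H_F$ is bounded on $V$ as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:main}

Let $n\ge2$, so that $\sigma$ is defined on all of $\Heis^n$. Choose $N$ so that its interior contains $\Omega$ and the support of $\sigma$, and then choose $m$ as in Section \ref{subsec:iteration}. Put $P_j=\sigma^{-1}$ for all $j$. Then \eqref{eq:phi} telescopes to
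$$
\phi_j=\delta_{M^{-j}}\circ\sigma^{-1}.
$$
Hypotheses (H1)--(H3) hold because $\sigma$ is $\ell$-periodic. Let $F$ be the map constructed in Proposition \ref{prop:iteration}. Since $\sigma^{-1}$ moves points a bounded distance, \eqref{eq:limit} gives $F(0,u)=[u,0,0,0]$. By \eqref{eq:Fj} we have $F_{j+1}\circ\delta_{1/m}=\delta_{1/M}\circ F_j$, and so
$$
F\circ\delta_{1/m}=\delta_{1/M}\circ F\qquad\text{on }T.
$$
Consequently the formulas $f=\delta_{M^j}\circ F\circ\delta_{m^{-j}}$ on $\delta_{m^j}(T)$, $j\ge0$, are consistent. They define a continuous injection $f:\Heis^n\to\Heis^n$ which has bounded linear dilatation, is a contact map off $V$, and satisfies $f\circ\delta_m=\delta_M\circ f$. By invariance of domain, $f$ is open. Its image is a neighborhood of the origin which is invariant under $\delta_M$, so it is all of $\Heis^n$. \qed

\subsection{Proof of Theorem \ref{thm:H1}}\label{subsec:H1}

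Let $n=1$. For a contact map $h$ put
$$
K(h)=\sup\|D_Hh\|\,\|(D_Hh)^{-1}\|,\qquad \nu(h)=\sup\|(D_Hh)^{-1}\,\partial_vD_Hh\|,
$$
where the suprema are taken over the domain of $h$ and over horizontal unit vectors $v$. The chain rule gives
\begin{equation}\label{eq:chain}
\nu(g\circ h)\le K(h)\,\sup\|D_Hh\|\;\nu(g)+\nu(h).
\end{equation}
If $p$ and $q$ are joined in the domain of $h$ by a horizontal curve of length $l$, then Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
\|D_Hh(p)^{-1}D_Hh(q)-I\|\le e^{\nu(h)l}-1 .
\end{equation}
The next lemma says that a slowly varying distortion can be cancelled on $\Omega$.

\begin{lemma}\label{lem:correction}
For each $K_1\ge1$ there are a tube $N=N_{R'}$ containing $\Omega$ in its interior, and constants $C_1\ge1$ and $\eta>0$, with the following property. If $g$ is a contact map on $N$ with $K(g)\le K_1$ and $\nu(g)\le\eta$, then there is a contact diffeomorphism $P$ of $\Heis^1$, equal to the identity outside $N$, such that $K(g\circ P|_\Omega)\le2$ and
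\begin{equation}\label{eq:P-bounds}
\|D_HP\|,\ \ \|(D_HP)^{-1}\|,\ \ \nu(P),\ \ |x\circ P-x|\ \le\ C_1 .
\end{equation}
\end{lemma}

\begin{proof}
For constants $a$ and $b$, the Hamiltonian $az+\frac12by^2$ generates, by \eqref{eq:field}, the flow
$$
\dot x=-by,\qquad \dot y=ay,\qquad \dot z=az-\tfrac12by^2 .
$$
Its time-one map has the constant horizontal differential
$$
B(a,b)=\begin{pmatrix}1&-b\int_0^1e^{as}\,ds\\[1mm] 0&e^a\end{pmatrix}.
$$
Let $A$ be a $2\times2$ matrix with $\det A>0$. The matrix $AB(a,b)$ is conformal exactly when the second column of $B(a,b)$ is $A^{-1}(iAe_1)$. This vector has positive second entry, so the condition determines a unique pair $(a,b)$. The pair depends smoothly on $A$ and does not change when $A$ is multiplied by a positive number. For $\|A\|\,\|A^{-1}\|\le K_1$ it therefore lies in a fixed closed disc $\Delta\subset\R^2$.

Choose a compactly supported smooth function $\varrho(y,z)$ which equals one near all trajectories of the above flows that start in $\Omega$, for times in $[0,1]$ and $(a,b)\in\Delta$. Choose $N$ so that its interior contains the support of $\varrho$. From now on, implicit constants depend only on $K_1$, $\varrho$ and $N$, and we assume $\eta\le1$.

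Given $g$, let $(a_0(x),b_0(x))\in\Delta$ be the pair associated with $A(x)=D_Hg[x,0,0]$. Since $\nu(g)\le\eta$, it is a Lipschitz function of $x$ with constant $O(\eta)$. Convolve it with a fixed mollifier. The result $(a(x),b(x))$ takes values in $\Delta$, differs from $(a_0,b_0)$ by $O(\eta)$, and has derivatives of orders one, two and three of size $O(\eta)$. Let $P$ be the time-one map of the Hamiltonian
$$
H=\varrho(y,z)\bigl(a(x)z+\tfrac12b(x)y^2\bigr).
$$
The field $Z_H$ is supported in $N$ and has $C^2$ norm $O(1)$. This gives \eqref{eq:P-bounds}, with $C_1$ independent of $\eta$.

Let $p\in\Omega$, and put $x_0=x(p)$ and $B=B(a_0(x_0),b_0(x_0))$. In a bounded range of $x$ about $x_0$, the field $Z_H$ differs by $O(\eta)$ in $C^1$ from the field obtained by replacing $(a(x),b(x))$ with the constant $(a_0(x_0),b_0(x_0))$. Hence $D_HP(p)=B+O(\eta)$. By \eqref{eq:paths} and \eqref{eq:gronwall}, we also have $D_Hg(P(p))=A(x_0)(I+O(\eta))$. Therefore
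$$
D_H(g\circ P)(p)=A(x_0)B\,\bigl(I+O(\eta)\bigr).
$$
Since $A(x_0)B$ is conformal, $K(g\circ P|_\Omega)\le2$ once $\eta$ is small.
\end{proof}

Apply the lemma with $K_1=2K(\sigma|_{N_\eps})$, and put
$$
C_*=C_1\sup_{N_\eps}\|D_H\sigma\|.
$$
None of $N$, $C_1$, $\eta$ and $C_*$ depends on $m$. We now take $m$ large and choose the maps $P_j$ inductively so that
\begin{equation}\label{eq:induction}
K(\phi_j|_\Omega)\le2,\qquad K(\phi_j)\le K_1C_1^2,\qquad \nu(\phi_j)\le2C_1 .
\end{equation}
Start with $P_0=\id$. Suppose that \eqref{eq:induction} holds for $j$, and let $g=\phi_j\circ\sigma\circ\delta_{1/M}$ on $N$. Since $\sigma(N_\eps)\subset\Omega$, we have $K(g)\le K_1$. By \eqref{eq:chain}, $\nu(\phi_j\circ\sigma|_{N_\eps})$ is at most a constant $C_2$ which is independent of $j$ and $m$. Hence $\nu(g)\le C_2/M$. We require that
$$
C_2/M\le\min\{\eta,C_1^{-2}\}.
$$
Let $P_{j+1}$ be the map which Lemma \ref{lem:correction} provides for $g$. Then $\phi_{j+1}=g\circ P_{j+1}$ satisfies the first two bounds in \eqref{eq:induction}, and \eqref{eq:chain} gives $\nu(\phi_{j+1})\le C_1^3\nu(g)+C_1\le2C_1$. This completes the induction.

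Hypothesis (H1) is contained in \eqref{eq:P-bounds}. Hypothesis (H2) follows from \eqref{eq:induction}, \eqref{eq:gronwall} and \eqref{eq:paths}. Moreover
\begin{equation}\label{eq:contraction}
\|D_H(\kappa\circ P_j)\|\le C_*/M\qquad\text{on }N,
\end{equation}
so (H3) holds once $M>C_*$. Let $F:T\to\Omega$ be the map of Proposition \ref{prop:iteration}, and define
$$
f=\chi_0^{-1}\circ F\ \text{ on }T,\qquad f=\id\ \text{ off }T .
$$
The map $f$ is the identity near $\partial T$. It is a continuous injection with bounded linear dilatation, and it is a contact map off $V$. It changes $\zeta$ and $t$ by bounded amounts, so it is proper. By invariance of domain, $f$ is a quasiconformal homeomorphism of $\Heis^1$.

It remains to estimate the dimension. By \eqref{eq:contraction}, \eqref{eq:one-step} and (H2),
\begin{equation}\label{eq:decay}
r_{j+i}(u')\lesssim(C_*/M)^i\,r_j(u)\qquad\text{if }i\ge0\text{ and }|u'-u|\lesssim M^{-j}.
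\end{equation}
Let $u\in\R$ and $0<\rho<1/C'$. Since $r_0(u)=1$, there is a largest $j$ with $r_j(u)>C'\rho$, and $r_j(u)\asymp\rho$ by \eqref{eq:consecutive}. By \eqref{eq:lower}, all points of $F(V)$ within distance $\rho$ of $F(0,u)$ have parameters in an interval about $u$ of length $\lesssim M^{-j}$. Divide this interval into $\lesssim M^i$ intervals whose length is a small multiple of $M^{-j-i}$. By \eqref{eq:upper} and \eqref{eq:decay}, each of them has an image of diameter $\lesssim(C_*/M)^i\rho$. The map $\chi_0^{-1}$ is bi-Lipschitz on compact subsets of $\interior\Omega$. So for every bounded segment $I\subset V$,
$$
\dim_Af(I)=\dim_AF(I)\le\frac{\log M}{\log(M/C_*)}.
$$
As $C_*$ does not depend on $m$, the right side is at most $s$ for large $m$. \qed

\section{Applications}\label{sec:applications}

\subsection{Global quasiconformal dimension}

\begin{corollary}
For every $n\ge1$, the global quasiconformal dimension of the vertical axis of $\Heis^n$ is one. If $n\ge2$ the infimum is attained, and there is a single quasiconformal self-map $f$ of $\Heis^n$ such that
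$$
\dim f(E)=\tfrac12\dim E\qquad\text{for all nonempty }E\subset V,
$$
where $\dim$ is any of $\dim_H$, $\dim_A$ and $\dim_L$.
\end{corollary}

\begin{proof}
A nondegenerate arc has Hausdorff dimension at least one, so the first assertion follows from Theorems \ref{thm:main} and \ref{thm:H1}. For the map of Theorem \ref{thm:main}, the distance $d(f(p),f(q))$ is a constant multiple of $d(p,q)^2$ when $p,q\in V$. Squaring all distances halves each of these dimensions.
\end{proof}

\subsection{Quasi-isometries of complex hyperbolic space}

\begin{proof}[Proof of Corollary \ref{cor:QI}]
Let $n=k-1\ge2$. The ideal boundary of $\C H^k$ is $\Heis^n\cup\{\infty\}$. The circle $V\cup\{\infty\}$ bounds a complex line, and $L\cup\{\infty\}$ bounds a totally real geodesic plane \cite{Goldman}. The map $f$ of Theorem \ref{thm:main} is quasisymmetric, so it extends to a quasi-M\"obius homeomorphism of the ideal boundary which fixes $\infty$. Such a homeomorphism is the boundary map of a quasi-isometry $\Phi$ of $\C H^k$ \cite{Paulin,BS}. Each of the two surfaces is the union of the geodesics which have both endpoints in its boundary circle. By the Morse lemma, the image under $\Phi$ of the geodesic with endpoints $p,q$ lies at uniformly bounded Hausdorff distance from the geodesic with endpoints $f(p),f(q)$. The corollary follows.
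\end{proof}

\section{An obstruction in the first Heisenberg group}\label{sec:obstruction}

The Cayley transform identifies $\Heis^1\cup\{\infty\}$ with the sphere $S^3\subset\C^2$, equipped with its standard contact structure. It takes $V\cup\{\infty\}$ to $\overline V=\{z_1=0\}$ and $L\cup\{\infty\}$ to $\overline L=S^3\cap\R^2$. Homeomorphisms of $\Heis^1$ extend to $S^3$, and locally uniform convergence to a homeomorphism becomes uniform convergence.

The \emph{Thurston--Bennequin number} $\tb(J)$ of a smooth horizontal knot $J\subset S^3$ is the linking number of $J$ with a small push-off in a direction transverse to the contact planes. Horizontal great circles have $\tb=-1$. We use two classical theorems.
\begin{itemize}
\item (Bennequin \cite{Bennequin}.) Every smooth horizontal unknot $J\subset S^3$ satisfies $\tb(J)\le-1$.
\item (Edwards--Kirby \cite[Theorem 5.1]{EK}.) Let $A\subset U\subset S^3$ with $A$ compact and $U$ open. Every homeomorphism of $S^3$ which is sufficiently close to the identity agrees on $A$ with a homeomorphism compactly supported in $U$.
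\end{itemize}

\begin{proposition}\label{prop:no-line}
No $g\in\mathcal S$ satisfies $g(V)=L$.
\end{proposition}

\begin{proof}
The coordinates $\zeta=\sqrt2\,z_1/|z_2|$ and $t=\arg z_2$ identify $\{z_2\ne0\}\subset S^3$ with $\Heis^1/\langle\tau_{2\pi}\rangle$ as a contact manifold. In these coordinates let $U=\{|\zeta|<1\}$, a solid torus with core $\overline V$. The twists $\Theta_{1}$ and $\Theta_{-1}$ of Example \ref{ex:twist} are contact embeddings of $U$ into $S^3$. They fix $\overline V$ and twist $U$ once, in opposite directions. So one of them, which we call $\Theta$, adds $1$ to the linking number of any two disjoint knots in $U$ that are homologous to the core.

Suppose that $g\in\mathcal S$ and $g(V)=L$. For small $a>0$, the horizontal great circle $L_a=e^{ia}\overline L$ is disjoint from $\overline L$, and it is the image of $\overline L$ under a homeomorphism compactly supported in $g(U)$. Hence $g^{-1}(L_a)$ is disjoint from $\overline V$, and it is the image of $\overline V$ under a homeomorphism compactly supported in $U$.

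Choose $h\in\mathcal S_0$ close to $g$, and put $J=h^{-1}(L_a)$. Then $J$ is disjoint from $\overline V$, so it is a smooth horizontal knot. The map $h$ preserves orientation, since it multiplies $\theta\wedge d\theta$ by a square. It therefore preserves linking numbers, and $\tb(J)=\tb(L_a)=-1$.

Apply the Edwards--Kirby theorem to $h^{-1}\circ g$, with $A=g^{-1}(L_a)$. It shows that $J=\Phi(\overline V)$ for some homeomorphism $\Phi$ compactly supported in $U$. In particular $J$, suitably oriented, is homologous in $U$ to the core. The smooth horizontal knot $\Theta(J)$ is the image of $\overline V$ under $\Theta\circ\Phi\circ\Theta^{-1}$, which extends by the identity to a homeomorphism of $S^3$. So $\Theta(J)$ is an unknot. But $\tb(\Theta(J))=\tb(J)+1=0$, which contradicts Bennequin's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Suppose that $f(V)$ contains a nondegenerate rectifiable arc, parametrized by arc length as $\omega$. By Pansu's theorem \cite{Pansu}, $\omega$ has a horizontal unit derivative at some interior point. After composing $f$ with a vertical translation in the source and an isometry in the target, and shifting the parameter, we may assume that $f(0)=\omega(0)=0$ and that
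$$
\delta_{1/r}(\omega(rs))\to[s,0,0]\qquad\text{as }r\to0,\text{ for every }s\in\R .
$$
Let $\rho_i\to0$, and choose $r_i\to0$ so that the maps $f_i=\delta_{1/r_i}\circ f\circ\delta_{\rho_i}$ satisfy $d(0,f_i(0,1))=1$. These maps belong to $\mathcal S$, fix the origin, and are uniformly quasisymmetric. Along a subsequence, $f_i$ and $f_i^{-1}$ therefore converge locally uniformly to a homeomorphism $g\in\mathcal S$ and to its inverse.

Every point of $L$ is a limit of points of $f_i(V)$, so $g^{-1}(L)\subset V$. Since $g^{-1}(L)$ is a properly embedded line, it is all of $V$. This contradicts Proposition \ref{prop:no-line}.
\end{proof}

\end{document}
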